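\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teor}{\indent Theorem}[section]
\newtheorem{prop}{\indent Proposition}[section]
\newtheorem{lema}{\indent Lemma}[section]
\newtheorem{defin}{\indent Definition}[section]
\newcommand{\C}{\mathbf{C}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\varepsilon}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\pf}{{\bf Proof.} }
\newcommand{\qed}{\hfill$\square$\par\medskip}

\begin{document}

\title{IRREDUCIBLE REPRESENTATIONS OF LIE SUPERALGEBRAS OF VECTOR FIELDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a single irreducibility criterion for the generalized Verma modules over the eight graded series and the five exceptional simple Lie superalgebras of vector fields. For $E(5,10)$ we also find the homology of the Kac--Rudakov complexes and the characters of all irreducible modules of finite type.
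\end{abstract}

\section{Introduction}

The irreducible conformal modules of finite type over the Cheng--Kac superalgebra $CK_6$ were classified in [MZ] and [BKL2]. The annihilation algebra of $CK_6$ is $E(1,6)$, one of the exceptional members of Kac's list [K1] of simple Lie superalgebras of vector fields. That classification is therefore one case of a problem which goes back to Rudakov [R] (see also [K2]). An irreducible module of finite type is a quotient of an induced module $M(\lambda)$. One wants to know when $M(\lambda)$ is reducible, and how large the quotient is.

The first question has been treated one algebra at a time, by solving the equations for singular vectors. See [R] for Lie algebras, [BL] for $W(m|n)$, [BKLR] and [BKL1] for the series with one even variable, [KR1] and [KR2] for $E(3,6)$ and $E(3,8)$, and [CCK1] for $E(5,10)$. The algebra $E(4,4)$ is studied in [CCK2] and in later work of the same authors. The results on the other series are surveyed in [GLS].

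In this paper we answer the first question for all these algebras at once (Theorem 3.1). The inducing module may be any irreducible highest weight module, of finite or infinite dimension. The answer is an explicit finite union of affine subspaces, written out in Section 6. As a special case we get a short proof of the main conclusion of [CCK1], the Kac--Rudakov conjecture on the degenerate weights of $E(5,10)$.

We then answer the second question for $E(5,10)$. We compute the homology of the complexes of [KR2] and [CCK1] (Theorem 7.1) and all irreducible characters (Theorem 8.1). To our knowledge the general criterion and these two theorems are new. The last two use the list of morphisms from [CCK1]. The two non-graded series $SHO^\sim$ and $SKO^\sim$ are not considered.

The starting point is the idea, used in [MZ] and [MMZ], of a triangular decomposition whose top is a conformal module of rank one. We move through a chain of decompositions, combining odd reflections [PS], [S] with localization [M] and Arkhipov's twisting functor [A]. Section 7 deforms the Tate resolutions of [EFS]. The relevance of $Gr(2,5)$ to $E(5,10)$ was pointed out in [C].

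\section{Basic Definitions}

The ground field is $\C$. Let $L=\bigoplus_{j\ge -d}L_j$ be a simple graded Lie superalgebra with $\dim L_j<\infty$. We assume that $L_-=\bigoplus_{j<0}L_j$ has a nonzero even part. Let $T$ be a finite dimensional abelian algebra of even diagonalizable derivations of $L$ which contains the grading derivation $E$. Denote the root spaces of $T$ by $L^\gamma$, and put $H=L^0$.

\begin{defin} The pair $(L,T)$ is admissible if

1) $H$ is even and $\ad H\subseteq T$;

2) for each root $\gamma$ of $L_-$, the subalgebra $\sum_{c>0}L^{c\gamma}$ is generated by one root vector, which is even or odd;

3) $\ad y:L\to L$ is onto for each even root vector $y\in L_-$.
\end{defin}

All modules are weight modules over $L+T$. For $\mu\in T^*$ we write $\bar\mu$ for its restriction to $H$. Let $N^L$ be the space of vectors of $N$ killed by $L$. We call $N$ {\it trivial} if $N=N^L$. Since $L=[L,L]$, we always have $(N/N^L)^L=0$.

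Choose $\eta\in T$ such that all roots are real on $\eta$, no nonzero root of $L_0$ vanishes on $\eta$, and non-proportional roots $\gamma$ of $L_-$ have different {\it slopes} $-\gamma(\eta)/\gamma(E)$. A root $\alpha$ of $L_0$ is positive if $\alpha(\eta)>0$. Let $F(\lambda)$ be the irreducible $(L_0+T)$-module with highest weight $\lambda\in T^*$. We let $L_{>0}$ act on it as zero, and put
$$M(\lambda)=U(L)\otimes_{U(L_{\ge0})}F(\lambda)=U(L_-)\otimes F(\lambda).$$
The irreducible quotient of $M(\lambda)$ is denoted by $\Irr(\lambda)$. It is irreducible over $L$ alone. Indeed, a nonzero $L$-submodule contains a vector killed by $L_{>0}$ and by the positive root vectors of $L_0$, and each weight component of this vector has the same property.

\section{Superalgebras of Vector Fields}

We take the polynomial versions of the following simple infinite dimensional superalgebras, as defined in [K1]:
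$$W(m|n),\quad S(m|n),\quad H(2m|n),\quad K(2m+1|n),$$
$$HO(n|n),\quad SHO(n|n),\quad KO(n|n+1),\quad SKO(n|n+1;\beta),$$
$$E(1,6),\quad E(3,6),\quad E(3,8),\quad E(4,4),\quad E(5,10).$$
In the second line $n\ge2$, and $n\geq 3$ for $SHO$.

In the series all coordinates have degree $1$, except the contact coordinate ($t$ or $\tau$), which has degree $2$. The coordinates are chosen in conjugate pairs where this makes sense, and $T$ consists of the derivations which are diagonal in them. The algebra $E(4,4)$ has its grading of depth one. The other exceptional algebras have their consistent gradings. For the exceptional algebras, $T$ is spanned by $E$ and a Cartan subalgebra of $L_0$.

\begin{prop} All these pairs are admissible. \end{prop}

\pf Conditions 1) and 2) are read off from $L_0$ and $L_-$. The root spaces of $L_-$ are one-dimensional and the roots are not proportional, with one exception. In $K(2m+1|2l+1)$ one ray contains an odd vector together with its square.

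Since $\ad y$ is locally nilpotent, $\bigcap_j(\ad y)^jL$ is an ideal. For 3) it is thus enough to show that this ideal contains $y$. For $W$, $S$ and the exceptional algebras, $y=\partial_x$ is a partial derivative in an even subalgebra of type $W$ or $S$, or in the algebra itself. We apply $(\ad y)^j$ to $x^j\partial_x$, adding a multiple of $x^{j-1}u\partial_u$ if the divergence has to vanish. For $H$ and $K$ we use the generating functions $p\,q^j$ (for $y=p$) and $t^j$ (for $y=1$). For the other four series $y$ is a coordinate function, say $\xi_1$, and we use $x_1^j\xi_1-jx_1^{j-1}x_2\xi_2$. \qed

Our problem is the following one.

\medskip
{\it For which $\lambda$ is the module $M(\lambda)$ irreducible?}
\medskip

Let $z_1,\dots,z_r$ be the generators from condition 2), one for each ray. Let $\gamma_k$ be the root of $z_k$, and order them so that the slopes satisfy $s_1>\dots>s_r$. We call $z_k$ {\it isotropic} if it is odd and $[z_k,z_k]=0$. Put $\delta_0=0$ and
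$$\begin{array}{lll}
\delta_k=\delta_{k-1}+\gamma_k,& H_k=[z_k,L^{-\gamma_k}]&\mbox{if $z_k$ is isotropic},\\[2pt]
\delta_k=\delta_{k-1}-\gamma_k,& H_k=H&\mbox{otherwise}.
\end{array}$$
For isotropic $z_k$ we have $\gamma_k(H_k)=0$, because $(\ad z_k)^2=0$. Consider the conditions
$$(C_k)\qquad\qquad (\lambda+\delta_{k-1})(H_k)\ne0 .$$

\begin{teor} Let $(L,T)$ be admissible.

(1) Suppose that $\bar\lambda=0$ or $\bar\lambda\ne-\bar\delta_r$. Then $M(\lambda)$ is irreducible if and only if $(C_1),\dots,(C_r)$ hold.

(2) Suppose that $\bar\lambda=-\bar\delta_r\neq0$, and that $L_{-1}$ is a nontrivial irreducible $L_0$-module which generates $L_-$. Then $M(\lambda)$ is irreducible if and only if $(C_1),\dots,(C_{r-1})$ hold.
\end{teor}

Part (2) concerns a single $L$-module. Its hypothesis on $L_{-1}$ fails for a few small members of the series, such as $K(1|2)$, and for them this one module is left out.

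If $\bar\lambda=0$, then $\Irr(\lambda)$ is one-dimensional and $(C_1)$ fails. So in Sections 4 and 5 we assume that $\bar\lambda\ne0$. We write
$$\lambda_k=\lambda+\delta_k,\qquad \varphi_s(\mu)={\rm Re}\,(\mu(\eta)+s\mu(E)).$$
The number $\varphi_s(\gamma_k)$ has the sign of $s_k-s$. We put $s_0=+\infty$ and $s_{r+1}=-\infty$.

\section{The case of a non-isotropic root}

Let $z=z_k$ be non-isotropic and let $\gamma=\gamma_k$. Put $y=z$ if $z$ is even, and $y=z^2$ if $z$ is odd. Since $\ad y$ is locally nilpotent, the powers of $y$ form an Ore set. Thus a module $N$ has a localization $N_y$, and $N\mapsto N_y$ is exact. Let $\Gamma N$ be the cokernel of $N\to N_y$. The element $z$ acts on $\Gamma N$ surjectively and locally nilpotently.

We call $N$ {\it bounded} if for each weight $\mu$ we have $N_{\mu-j\gamma}=0$ for all large integers $j$.

\begin{lema} If $N$ is bounded, then $z$ is injective on $N/N^L$. \end{lema}

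\pf Let $v\in N$ be a weight vector with $yv=0$, and let $x\in L$ be a weight vector. By condition 3), $x=(\ad y)^jx_j$ for some weight vector $x_j$. Boundedness gives $x_jv=0$ for large $j$. Hence $xv=y^jx_jv=0$, and so $v\in N^L$. Now apply this to $N/N^L$ in place of $N$. \qed

\begin{lema} Let $V$ be a nontrivial irreducible bounded module, and let the weight spaces of $V_y$ be finite dimensional. Then every proper submodule of $\Gamma V$ is trivial, and $\Gamma V/(\Gamma V)^L$ is a nontrivial irreducible module. \end{lema}

\pf By Lemma 4.1, $V\subseteq V_y$. Let $K/V$ be a proper submodule of $V_y/V$, and put
$$K'=\{v\in V_y \mid y^{-j}v\in K\mbox{ for all }j\ge0\}.$$
For $x\in L$, the operator $y^{-j}x$ is a finite linear combination of the operators $(\ad y)^i(x)y^{-j-i}$. Therefore $K'$ is a submodule, and it is stable under $y^{-1}$. If $K'\neq0$, then it meets $V$, so it contains $V$ and equals $V_y$. This is impossible, so $K'=0$.

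The subspaces $y^jK\cap(V_y)_\mu$ decrease with $j$, and their intersection lies in $K'$. Hence they vanish for large $j$, which means that $K$ is bounded. By Lemma 4.1 the $y$-torsion module $K/V$ is trivial. Finally, $\Gamma V\ne0$ because $V$ is bounded, and $\Gamma V$ is not trivial because $z$ acts on it surjectively. \qed

Define $M_0=M(\lambda)$. Put $M_k=M_{k-1}$ if $z_k$ is isotropic. Otherwise put $M_k=\Gamma M_{k-1}$, where $\Gamma$ is taken with respect to $z_k$. Let $c_k(x)$ be $1+x$ in the first case and $1+x+x^2+\cdots$ in the second. Let $e_k$ be the number of non-isotropic vectors among $z_1,\dots,z_k$. Then $e_r=\dim (L_-)_{\bar0}$.

\begin{lema} (a) $\ch M_k=e^{\delta_k}\ch F(\lambda)\prod_{i\le k}c_i(e^{-\gamma_i})\prod_{i>k}c_i(e^{\gamma_i})$.

(b) $H^j(L_-,M_k)\simeq H^{j+e_k}(L_-,M_0)$ as $(L_0+T)$-modules, for all $j\in\mathbf Z$.

(c) If $z_k$ is non-isotropic, then $M_{k-1}$ is bounded, $M_{k-1}^L=0$, and the weight spaces of $(M_{k-1})_y$ are finite dimensional.
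\end{lema}

\pf We use the standard fact that $H^j(L_-,U(L_-))$ is one-dimensional for $j=e_r$ and zero otherwise. (The PBW filtration reduces it to the case of a polynomial algebra tensored with an exterior algebra.) Thus $H^j(L_-,M_0)$ vanishes for $j\ne e_r$. For $j=e_r$ it is $F(\lambda)$ tensored with a one-dimensional module.

We argue by induction on $k$. For $k=0$, (a) is the PBW theorem. An isotropic step only rewrites $1+e^\gamma$ as $e^\gamma(1+e^{-\gamma})$.

Let $z_k$ be non-isotropic and write $\ch M_{k-1}=P\,c_k(e^{\gamma_k})$. The function $\varphi_{s_k}$ is negative on the negative roots of $L_0$, on $-\gamma_i$ for $i<k$, and on $\gamma_i$ for $i>k$. So it takes each value on only finitely many terms of $P$. In particular $M_{k-1}$ is bounded.

Since $e_{k-1}<e_r$, we have $H^0(L_-,M_{k-1})=0$. By Lemma 4.1, $z_k$ is injective on $M_{k-1}$. Hence $M_{k-1}$ is a free $\C[z_k]$-module, with a basis of character $P$. This gives (c) and (a).

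On each space of cochains of $L_-$ with values in $(M_{k-1})_y$, the element $y$ acts as the sum of a nilpotent operator and an invertible operator, and the two commute. So $y$ acts invertibly. But it acts as zero on cohomology, hence $H^*(L_-,(M_{k-1})_y)=0$. The long exact sequence gives (b). \qed

By (a), for $s_{k+1}<s<s_k$ the weight $\lambda_k$ is the only weight of $M_k$ at which $\varphi_s$ is maximal. Its multiplicity is one.

Put $V_0=\Irr(\lambda)$. Put $V_k=V_{k-1}$ if $z_k$ is isotropic, and $V_k=\Gamma V_{k-1}/(\Gamma V_{k-1})^L$ otherwise. By Lemma 4.2 each $V_k$ is a nontrivial irreducible quotient of $M_k$, say $V_k=M_k/K_k$. We say that $\lambda_k$ {\it survives} if it is a weight of $V_k$. Clearly $\lambda_0$ survives.

\begin{lema} For each $k$, the module $M(\lambda)$ is irreducible if and only if $K_k$ is trivial. \end{lema}

\pf For $k=0$ this follows from $M_0^L=0$. Let $z_k$ be non-isotropic. If $K_{k-1}$ is trivial, then it is zero by Lemma 4.3(c), and so $K_k=M_k^L$.

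Conversely, let $K_k$ be trivial. Since $z_k$ is injective on $V_{k-1}$, the sequence
$$0\to\Gamma K_{k-1}\to M_k\to\Gamma V_{k-1}\to0$$
is exact. So $\Gamma K_{k-1}\subseteq K_k$ is trivial. As $z_k$ acts on it surjectively, it is zero. Then $K_{k-1}=z_kK_{k-1}$, and boundedness forces $K_{k-1}=0$. \qed

\begin{lema} Let $z_k$ be non-isotropic and let $\lambda_{k-1}$ survive. Then $\lambda_k$ survives if and only if $\bar\lambda_k\ne0$. \end{lema}

\pf Let $0\neq v\in V_{k-1}$ have weight $\lambda_{k-1}$. Since $\lambda_{k-1}-\gamma_k$ is not a weight of $V_{k-1}$, the vector $z_k^{-1}v$ is nonzero in $\Gamma V_{k-1}$. Its weight is $\lambda_k$. If $\bar\lambda_k\neq0$, then it does not lie in $(\Gamma V_{k-1})^L$.

Now suppose that $\lambda_k$ survives. Choose $s\in(s_{k+1},s_k)$ such that $\varphi_s$ vanishes on no nonzero root. For the resulting triangular decomposition, $V_k$ is the irreducible module with highest weight $\lambda_k$. If $\bar\lambda_k=0$, this module is trivial, a contradiction. \qed

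\section{The case of an isotropic root}

\begin{lema} Let $z_k$ be isotropic and let $\lambda_{k-1}$ survive. Then $\lambda_k$ survives if and only if $(C_k)$ holds. \end{lema}

\pf Let $0\neq v\in V_{k-1}$ have weight $\lambda_{k-1}$. Let $L'$ be the sum of the root spaces on which $\varphi_{s_k}$ vanishes. It is spanned by $z_k$, $H$ and some root vectors of $L_{>0}$, and the latter kill $v$.

The weight spaces of the irreducible module $V_{k-1}$ on which $\varphi_{s_k}$ is maximal form an irreducible $(L'+T)$-module. By the PBW theorem this module is $\C v+\C z_kv$. So $\lambda_k$ survives if and only if $z_kv\ne0$.

For $x\in L^{-\gamma_k}$ we have $xz_kv=\lambda_{k-1}([x,z_k])v$. If $(C_k)$ holds, this shows that $z_kv\ne0$. If it fails, then $\C z_kv$ is a proper $(L'+T)$-submodule, hence zero. \qed

For isotropic $z_k$, condition $(C_k)$ implies $\bar\lambda_{k-1}\neq0$ and $\bar\lambda_k\ne0$. So Lemmas 4.5 and 5.1 give, for each $p\le r$:
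$$\lambda_0,\dots,\lambda_p\mbox{ all survive}\iff (C_1),\dots,(C_p)\mbox{ hold and }\bar\lambda_p\neq0.\qquad(*)$$

\begin{lema} The space $W=H^0(L_-,M_r)$ is isomorphic to $F(\lambda_r)$. It lies in every nonzero submodule of $M_r$. \end{lema}

\pf By Lemma 4.3(b), $W$ is an irreducible $(L_0+T)$-module. By Lemma 4.3(a), the eigenspace of $E$ on $M_r$ with the lowest eigenvalue has highest weight $\lambda_r$. It is killed by $L_-$, so it equals $W$. The algebra $L_-$ acts on $M_r$ locally nilpotently. Hence every nonzero submodule meets $W$. \qed

{\bf Proof of Theorem 3.1.} Recall that $M_k^L=0$ before the last non-isotropic step, and that $M_k=M_r$ after it.

(1) Here $\bar\lambda_r\ne0$, so $M_r^L=0$ by Lemma 5.2. If $M(\lambda)$ is irreducible, then all $K_k$ are zero by Lemma 4.4. So all $\lambda_k$ survive, and $(*)$ applies. Conversely, if $(C_1),\dots,(C_r)$ hold, then $\lambda_r$ survives. So $K_r$ does not contain $W$, and $K_r=0$.

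(2) Here $\dim W=1$. The submodule generated by $W$ is irreducible by Lemma 5.2, and its highest weight vanishes on $H$. Hence $M_r^L=W\subseteq K_r$.

If $M(\lambda)$ is irreducible, then the only weight which a module $K_k$ can have is $\lambda_r$, and this happens only when $M_k=M_r$. So $\lambda_0,\dots,\lambda_{r-1}$ survive, and $(*)$ applies.

Conversely, let $(C_1),\dots,(C_{r-1})$ hold. Since $L_{-1}$ generates $L_-$, the root $\gamma_r$ is the lowest weight of $L_{-1}$. Thus $\bar\gamma_r\ne0$ and $\bar\lambda_{r-1}=\pm\bar\gamma_r\ne0$. By $(*)$, $V_{r-1}$ has a nonzero vector $v$ of weight $\lambda_{r-1}$. Then $\lambda_r-\gamma_r$ is a weight of $V_r$. It is the weight of $v$ if $z_r$ is isotropic, and of $z_r^{-2}v$ otherwise. Its multiplicity in $M_r$ is one, so it is not a weight of $K_r$.

By Lemma 4.3(b), $H^1(L_-,M_r)=0$. Therefore
$$H^0(L_-,M_r/W)\simeq H^1(L_-,W)\simeq L_{-1}^*\otimes W.$$
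This is an irreducible $L_0$-module with the weight $\lambda_r-\gamma_r$. It lies in every nonzero submodule of $M_r/W$. Hence $K_r=W$, and Lemma 4.4 finishes the proof. \qed

\section{Degenerate weights}

We call $\lambda$ {\it degenerate} if $M(\lambda)$ is reducible.

\begin{prop} Let $L$ belong to one of the eight series, and let $\lambda$ be as in Theorem 3.1(1). Then $\lambda$ is degenerate if and only if $\bar\lambda\in-\bar\delta_{k-1}+\C\bar\gamma_k$ for some isotropic $z_k$, or $\bar\lambda=-\bar\delta_{k-1}$ for some non-isotropic $z_k$. \end{prop}

\pf Let $z$ be an isotropic generator with root $\gamma$. We must show that $[z,L^{-\gamma}]$ is the whole of $\ker\bar\gamma$.

For $W$ and $S$ we have $z=\partial_\xi$. If $h\in\ker\bar\gamma$, then $\xi h\in L$ and $[z,\xi h]=h$.

For $H$, $K$, $HO$ and $KO$ we use generating functions. Let $z$ be a coordinate, and let $\theta$ be the conjugate odd coordinate. The space $L^{-\gamma}$ consists of the products $\theta h$ with $h\in H$. We have $[z,\theta h]\equiv\pm h$ modulo $\C\theta z$. So $\ad z$ is injective on $L^{-\gamma}$, and this space has the same dimension as $\ker\bar\gamma$.

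On passing to $SHO$ and $SKO$, the divergence imposes one linear condition on $H$ and at most one on $L^{-\gamma}$. Also $\bar\gamma$ remains nonzero. So the conclusion is the same.

There remains $z=1$ in $KO$ and $SKO$, where $\ad z$ is a multiple of $\partial_\tau$. Put $y_i=x_i\xi_i$. The space $\ker\bar\gamma$ consists of the functions $h=\sum a_iy_i$, with $\sum a_i=0$ in the case of $SKO$. In $KO$ we take $\tau h$. In $SKO$ its divergence is a multiple of $h$. It can be cancelled by a combination of the $y_iy_j$, whose divergences are $\pm(y_i-y_j)$.

The passage to a derived algebra does not affect any of these root spaces. \qed

For example, take $KO(n|n+1)$ or $SKO(n|n+1;\beta)$ with the order $x_1,\dots,x_n,1,\xi_n,\dots,\xi_1$. Let $\alpha_i$ and $\omega$ be the $H$-weights of $x_i$ and of $1$, and put $\pi_k=\alpha_1+\dots+\alpha_k$. The weights of Proposition 6.1 are
$$-\pi_{k-1}+c\alpha_k,\qquad -\pi_n+c\omega,\qquad -\pi_n-\omega+\sum_{i>k}(\omega-\alpha_i)\qquad(c\in\C,\ 1\le k\le n).$$

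We now turn to $E(5,10)$. Its even part consists of the divergence-free vector fields in $x_1,\dots,x_5$, and its odd part of the closed $2$-forms. The bracket of two forms is the field $\xi$ with $i_\xi{\rm vol}=\omega\wedge\omega'$. Let $V=\sum\C x_i$ and $d_{ij}=dx_i\wedge dx_j$. Then $L_{-2}=V^*$, $L_{-1}=\Lambda^2V$ and $L_0=sl(V)$. Weights of $H$ are written as $5$-tuples modulo $(1,1,1,1,1)$, and $\rho=(4,3,2,1,0)$.

\begin{prop} Let $L=E(5,10)$ and $\bar\lambda+\rho=(l_1,\dots,l_5)$. Then $\lambda$ is degenerate if and only if $l_a-l_b=l_b-l_c=1$ for some $a<b<c$. \end{prop}

\pf Let $\{a,b,c\}$ be the complement of $\{i,j\}$. The root space opposite to $d_{ij}$ consists of the forms $k_ax_ad_{bc}+k_bx_bd_{ca}+k_cx_cd_{ab}$ with $k_a+k_b+k_c=0$. The bracket of such a form with $d_{ij}$ is $\pm(k_ax_a\partial_a+k_bx_b\partial_b+k_cx_c\partial_c)$. So the condition at $d_{ij}$ fails exactly when the coordinates $a,b,c$ of $\bar\lambda+\bar\delta_{k-1}$ are equal.

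For $\eta=(40,-4,-11,-12,-13)$ we get the following order, with $\bar\delta_{k-1}$ written below $z_k$.
$$\begin{array}{cccccccc}
d_{12}&d_{13}&d_{14}&d_{15}&\partial_5&\partial_4&\partial_3&\partial_2\\
00000&11000&21100&31110&41111&41112&41122&41222\\[4pt]
d_{23}&d_{24}&d_{25}&\partial_1&d_{34}&d_{35}&d_{45}\\
42222&43322&44332&45333&55333&55443&55544
\end{array}$$
Thus $\bar\delta_r=0$. At each $d_{ij}$, the coordinates $a<b<c$ of $\bar\delta_{k-1}-\rho$ are consecutive increasing integers. This gives the ten stated equations. Each of the five weights $-\bar\delta_{k-1}$ which come from the $\partial_i$ satisfies one of them. \qed

For $E(4,4)$ we have $T=H=\sum\C x_i\partial_i$. The odd generator $dx_i$ has the root $\e_i-\frac12\sum\e_j$. As above, its space $H_k$ is the Cartan subalgebra of $sl_3$ in the other three variables. For $\eta=(6,-1,-2,-3)$ the order is $dx_1,\partial_4,\partial_3,\partial_2,dx_2,dx_3,dx_4,\partial_1$, and $\delta_r=0$. Theorem 3.1 shows that a weight $(a,b,c,d)$ is degenerate exactly when it equals $\frac12(-1,1,1,-1)$ or satisfies one of
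$$b=c=d,\qquad a=c=d,\qquad a=b+1=d,\qquad a=b+1=c+1.$$

\section{Complexes over $E(5,10)$}

From now on $L=E(5,10)$ and $\dim F(\lambda)<\infty$. We write $\lambda=[a,b,c,d]$ in terms of fundamental weights, so that $V=F[1,0,0,0]$ and $L_1=F[1,1,0,0]$. By Proposition 6.2 the degenerate weights are
$$[m,n,0,0],\qquad[m,0,0,n],\qquad[0,0,n,m]\qquad(m,n\ge0).$$

Modules are graded by {\it depth}: $F(\lambda)$ has depth $0$ and $L_{-j}$ raises depth by $j$. The module $N\sh j$ is $N$ with all depths raised by $j$. The variable $t$ records depth, and parities are ignored.

We use the following theorem of [CCK1]. Up to scalars, the nonzero morphisms of positive degree between the modules $M(\lambda)$ are the maps
$$\begin{array}{ll}
\nabla_A:M[m,n+1,0,0]\to M[m,n,0,0],&\nabla_D:M[m+3,0,0,0]\to M[m,0,0,0],\\
\nabla_B:M[m+1,0,0,n]\to M[m,0,0,n+1],&\nabla_E:M[0,0,0,m]\to M[0,0,0,m+3],\\
\nabla_C:M[0,0,n,m]\to M[0,0,n+1,m],&\nabla_7:M[2,0,0,0]\to M[0,0,0,2],\\
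&\nabla_{11}:M[1,0,0,0]\to M[0,0,0,1],
\end{array}$$
together with the following compositions, all of which are nonzero:
$$\begin{array}{ll}
\nabla_B\nabla_A\mbox{ on }M[m+1,1,0,0],&\nabla_C\nabla_B\nabla_A\mbox{ on }M[1,1,0,0],\\
\nabla_C\nabla_B\mbox{ on }M[1,0,0,m],&\nabla_C\nabla_D\mbox{ on }M[3,0,0,0],\\
\nabla_C\nabla_A\mbox{ on }M[0,1,0,0],&\nabla_E\nabla_A\mbox{ on }M[0,1,0,0].
\end{array}$$
The maps $\nabla_A,\nabla_B,\nabla_C$ have degree $1$. The maps $\nabla_D,\nabla_E$ have degree $4$, and $\nabla_7,\nabla_{11}$ have degrees $7$ and $11$.

For a fixed $m$ consider the rows
$$\cdots\xrightarrow{\nabla_A}M[m,1,0,0]\xrightarrow{\nabla_A}M[m,0,0,0],\qquad
M[0,0,0,m]\xrightarrow{\nabla_C}M[0,0,1,m]\xrightarrow{\nabla_C}\cdots.$$
Let ${\cal A}_k$ and ${\cal C}_k$ be their homology at $M[m,k,0,0]$ and at $M[0,0,k,m]$. We join the two rows into a sequence ${\cal K}_m$. For $m=2$ the link is $\nabla_7$. For $m\ge3$ the link is
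$$\xrightarrow{\nabla_D}M[m-3,0,0,0]\xrightarrow{\nabla_B}\cdots\xrightarrow{\nabla_B}M[0,0,0,m-3]\xrightarrow{\nabla_E}.$$
Let $L^*$ and $\hat L^*$ be the graded duals of $L$ and of $\hat L=L+\C E$, with $L_{-2}^*$ in depth $0$. Since $L$ is simple, $L^*=\Irr[1,0,0,0]$.

\begin{teor} (1) The sequence ${\cal K}_m$ is exact for every $m\ge2$.

(2) For $m\le1$ the only nonzero homology of the two rows is
$$\begin{array}{lllll}
m=0:&{\cal A}_0=\C,&{\cal A}_1=L^*\sh2,&{\cal C}_1=L^*\sh9,&{\cal C}_2=\C\sh7;\\
m=1:&{\cal A}_0=\hat L^*,&{\cal A}_1=L^*\sh4,&{\cal C}_0=L^*\sh{11},&{\cal C}_1=\hat L^*\sh7.
\end{array}$$
\end{teor}

Let $Y$ be the Grassmannian of planes in $V$, with tautological bundle $\cal S$ and Pl\"ucker coordinates $p_{ij}$. Put ${\cal F}(n)=S^m{\cal S}^*\otimes{\cal O}(n)$. This is a sheaf of $L_0$-modules, on which we let $L_{>0}$ act as zero. Then
$${\cal M}(n)=U(L)\otimes_{U(L_{\ge0})}{\cal F}(n)=U(L_-)\otimes{\cal F}(n)$$
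is a sheaf of $L$-modules.

\begin{lema} The formula $\nabla(u\otimes s)=\sum_{i<j}ud_{ij}\otimes p_{ij}s$ defines morphisms of sheaves of $L$-modules ${\cal M}(n)\to{\cal M}(n+1)$, $n\in\mathbf Z$. They form an exact sequence. \end{lema}

\pf The map $s\mapsto\sum d_{ij}\otimes p_{ij}s$ commutes with $L_0$, and its image is killed by $L_{\ge2}$. For $X\in L_1$ we have
$$X\sum d_{ij}\otimes p_{ij}s=\Big(\sum[X,d_{ij}]\cdot p_{ij}\Big)s+\sum p_{ij}\,\big([X,d_{ij}]\cdot s\big).$$
The first sum defines an $L_0$-homomorphism $L_1\to L_{-1}^*$, so it is zero.

Regard $s$ as a function of a basis $v_1,v_2$ of the plane. Then $Q=\sum p_{ij}d_{ij}=dv_1\wedge dv_2$. The second sum is the derivative of $s$ in the direction $-(\xi v_1,\xi v_2)$, where $\xi=[X,Q]$. But $i_\xi{\rm vol}=X\wedge dv_1\wedge dv_2$, so $\xi v_1=\xi v_2=0$. Hence $\nabla$ is a morphism.

The map $\nabla$ is right multiplication by $Q$, and $Q^2=0$. On the open set $p_{ij}\ne0$, the element $Q/p_{ij}$ can replace $d_{ij}$ in a basis of $L_{-1}$. Exactness now follows from the PBW theorem. \qed

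{\bf Proof of Theorem 7.1.} Take the \v Cech complexes of the sheaves ${\cal M}(n)$ for a finite affine cover. They form a double complex of $L$-modules with finitely many rows, each of them exact. So there is a spectral sequence of $L$-modules
$$E_1^{n,i}=U(L_-)\otimes H^i(Y,{\cal F}(n))\ \Longrightarrow\ 0 .$$
The differential $d_q:E_q^{n,i}\to E_q^{n+q,\,i-q+1}$ has degree $q$. We apply Bott's theorem [B] to the shifted weight $(4,3,2,1-n,-n-m)$. The only nonzero cohomology is
$$\begin{array}{ll}
H^0=F[0,0,n,m]&\mbox{for }n\ge0,\\
H^3=F[-n-4,0,0,m+n+1]&\mbox{for }-m-1\le n\le-4,\\
H^6=F[m,-m-n-5,0,0]&\mbox{for }n\le-m-5.
\end{array}\qquad(**)$$

(1) Let $m\ge3$. The only possible higher differentials are the two maps $d_4$ which go from the end of one row to the beginning of the next. For $m=2$ the middle row is absent, and the only one is $d_7:E_7^{-7,6}\to E_7^{0,0}$. In both cases $E_\infty=0$ says exactly that the rows, joined by these maps, form an exact sequence of Verma modules.

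A morphism of positive degree is never onto, so no map of this sequence is zero. By [CCK1] the maps are those of ${\cal K}_m$, up to scalars.

(2) Let $m\le1$. The maps $d_1$ in row $0$ are given by multiplication of sections, so they are nonzero. By Serre duality the same holds in row $6$. Thus these are the $\nabla_C$-row and the $\nabla_A$-row. The differential $d_7$ gives isomorphisms
$${\cal C}_{2-m-k}\simeq{\cal A}_k\sh7\qquad(k\in\mathbf Z),\qquad(***)$$
where terms with a negative index are zero.

Let $h(N)$ be the Hilbert series of $N$. Counting divergence-free fields and closed forms, we get
$$h(U(L_-))=\frac{(1+t)^{10}}{(1-t^2)^5},\qquad h(L^*)=\frac{5+10t-t^2-10t^3+5t^5-t^7}{(1-t^2)^5}.$$
By Weyl's dimension formula, $\sum_k\dim F[m,k,0,0]\,x^k$ equals $(1+3x+x^2)/(1-x)^7$ for $m=0$ and $5(1+x)/(1-x)^7$ for $m=1$. Substituting $x=-t$ and multiplying by $h(U(L_-))$, we find
$$\sum_k(-t)^kh({\cal A}_k)=\left\{\begin{array}{ll}1-t^3h(L^*),&m=0,\\[2pt] t^2+(1-t^5)h(L^*),&m=1.\end{array}\right.$$

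{\it The case $m=0$.} If $ud_{ij}=0$ for all $i,j$, then $u\partial_k=0$, and so $u=0$. Thus ${\cal C}_0=0$, and ${\cal A}_2=0$ by $(***)$. Clearly ${\cal A}_0=\C$. Hence $h({\cal A}_1)=t^2h(L^*)$.

The top of ${\cal A}_1$ is five-dimensional, and the center of $SL_5$ acts on it as on $V^{\otimes6}$. So the top is $V$. It generates a submodule with the quotient $L^*\sh2$. The Hilbert series then shows that ${\cal A}_1=L^*\sh2$.

{\it The case $m=1$.} The vectors of least depth in ${\cal C}_0=\ker\nabla_C$ are singular. Since $\nabla_C$, $\nabla_C\nabla_B$ and $\nabla_C\nabla_B\nabla_A$ are nonzero, they can come only from $\nabla_{11}$. So ${\cal A}_1$ vanishes in depths less than $4$. It follows that $h({\cal A}_0)\equiv h(L^*)+t^2=h(\hat L^*)$ modulo $t^5$.

The module $\hat L^*$ is generated by its top $V$, because the centralizer of $L_-$ in $\hat L$ is $L_{-2}$. Its part of depth one is $L_{-1}^*\not\simeq F[1,1,0,0]$. Hence there is a surjection $\pi:{\cal A}_0\to\hat L^*$, and it is bijective in depths at most $4$.

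As an $L_{-2}$-module, $\hat L$ consists of the fields $\xi$ with $d({\rm div}\,\xi)=0$ and the forms $\omega$ with $d\omega=0$. So $\hat L^*$ has a presentation over $\C[\partial_1,\dots,\partial_5]$ with generators in depths $0,1$ and relations in depths $3,4$.

In particular ${\cal A}_0/L_{-2}{\cal A}_0$ vanishes in depth $2$. It is a quotient of $\Lambda(L_{-1})\otimes V$, so it vanishes in all greater depths as well. Thus ${\cal A}_0$ has the same generators as $\hat L^*$, and they satisfy the same relations. Therefore $\pi$ is an isomorphism.

Now $h({\cal A}_1)=t^4h(L^*)$. So ${\cal C}_0$ is nonzero and has the top $V$ in depth $11$. As before, ${\cal C}_0=L^*\sh{11}$. The remaining terms are given by $(***)$. \qed

\section{Characters of $E(5,10)$}

Put ${\cal R}=\ch L^*=\sum_jt^{j+2}\ch L_j^*$ and
$${\cal D}=\ch U(L_-)=\frac{\prod_{i<j}(1+te^{\e_i+\e_j})}{\prod_i(1-t^2e^{-\e_i})}.$$
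To a degenerate weight $\lambda$ we attach an odd root $\beta$:
$$\begin{array}{ll}
\beta=\e_1+\e_2&\mbox{for }\lambda=[m,n,0,0],\\
\beta=\e_1+\e_5&\mbox{for }\lambda=[m,0,0,n],\ n\ge1,\\
\beta=\e_4+\e_5&\mbox{for }\lambda=[0,0,n,m],\ n\ge1.
\end{array}$$
We define
$$\Theta(\lambda)=\frac{\cal D}{\sum_{w\in S_5}{\rm sgn}(w)e^{w\rho}}\ \sum_{w\in S_5}{\rm sgn}(w)\,w\Big(\frac{e^{\lambda+\rho}}{1+te^{\beta}}\Big).$$

\begin{teor} If $\lambda$ is not degenerate, then $\ch\Irr(\lambda)={\cal D}\ch F(\lambda)$. If $\lambda$ is degenerate, then $\ch\Irr(\lambda)=\Theta(\lambda)$, except for the following weights:
$$\begin{array}{l|l}
\lambda&\ch\Irr(\lambda)\\ \hline
{[0,0,0,0]}&1\\
{[1,0,0,0]}&{\cal R}\\
{[0,0,1,0]}&\Theta(\lambda)-t^6\\
{[1,0,0,1]}&\Theta(\lambda)-t^6\Theta[2,0,0,0]\\
{[1,0,0,2]}&\Theta(\lambda)-t^3{\cal D}+t^7\Theta[3,0,0,0]\\
{[1,0,0,n]},\ n\ge3&\Theta(\lambda)-t^3\Theta[0,0,0,n-2]\\
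{[0,1,0,0]}&\Theta(\lambda)-t^3\Theta[3,0,0,0]-t^2{\cal R}\\
{[1,1,0,0]}&\Theta(\lambda)-t^3\Theta[4,0,0,0]-(t^4+t^9){\cal R}\\
{[m,1,0,0]},\ m\ge2&\Theta(\lambda)-t^3\Theta[m+3,0,0,0]
\end{array}$$
\end{teor}

\begin{lema} Let $\psi:M(\lambda)\to M(\mu)$ have the largest degree among the nonzero morphisms into $M(\mu)$. Then $\im\psi\simeq\Irr(\lambda)$, up to a shift. \end{lema}

\pf The vectors of least depth in a nonzero graded submodule of $\im\psi$ are singular. Their depth is at most $\deg\psi$. So they lie in the top of $\im\psi$, which generates $\im\psi$. \qed

{\bf Proof of Theorem 8.1.} The first statement and the first two lines of the table are clear. Let $F(\lambda)=H^i(Y,{\cal F}(n))$ as in $(**)$, with $i=6,3,0$ for the three choices of $\beta$. The permutation in Bott's theorem moves the last two coordinates to the positions of $\beta$. Hence
$$\Theta(\lambda)=(-1)^i{\cal D}\sum_{k\ge0}(-t)^k\chi(Y,{\cal F}(n-k)),$$
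where $\chi$ is the equivariant Euler characteristic. This is the alternating sum of the characters of $M(\lambda)$ and of all terms which precede it in the spectral sequence. If the sequence is exact up to and including $M(\lambda)$, then $\Theta(\lambda)$ is the character of the image of the outgoing map, with its top placed in depth $0$.

\medskip
{\it Case 1.} Let $\lambda$ be $[m,n,0,0]$ with $n\ge2$, or $[m,0,0,0]$ with $m\ge2$, or $[m,0,0,n]$ with $n\ge1$ and $m\ne1$, or $[0,0,n,m]$ with $n\ge1$. The list of morphisms shows that Lemma 8.1 applies to the outgoing map. Theorem 7.1 gives $\ch\Irr(\lambda)=\Theta(\lambda)$, unless $\lambda=[0,0,n,m]$ with $m\le1$.

In that case $\Theta(\lambda)$ also contains the terms $(-t)^{n+m+5+k}\ch{\cal A}_k$ and, for $j\le n$, the terms $(-t)^{n-j}\ch{\cal C}_j$. By $(***)$ they cancel in pairs. The only exception is $\lambda=[0,0,1,0]$, where $t^6\ch{\cal A}_0=t^6$ remains.

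\medskip
{\it Case 2.} Let $\lambda=[1,0,0,n]$ with $n\ge1$. By Lemma 8.1, $\Irr(\lambda)\simeq\im\nabla_C\nabla_B$. By Case 1, $\im\nabla_B$ is the largest proper graded submodule of $M[0,0,0,n+1]$. So it contains $\ker\nabla_C$, and
$$\ch\Irr(\lambda)=\Theta(\lambda)-t^{-1}\ch\ker\nabla_C .$$
By the exactness of ${\cal K}_{n+1}$ and Case 1, this kernel is $\Irr[2,0,0,0]\sh7$ for $n=1$, and $\Irr[0,0,0,n-2]\sh4$ for $n\ge3$. For $n=2$ it is $(M[0,0,0,0]/\im\nabla_D)\sh4$.

\medskip
{\it Case 3.} Let $\lambda=[m,1,0,0]$. Let $\psi$ be the map out of $M[m,0,0,0]$ in ${\cal K}_{m+3}$. It is $\nabla_E$ for $m=0$ and $\nabla_B$ otherwise. Its kernel is $\Irr[m+3,0,0,0]\sh4$. This kernel lies in $\im\nabla_A$, since ${\cal A}_0$ has no such composition factor. Therefore
$$t^{-1}\ch\im\psi\nabla_A=\Theta(\lambda)-\ch{\cal A}_1-t^3\Theta[m+3,0,0,0],$$
where $\im\psi\nabla_A$ carries the grading of $\im\nabla_A/\ker\psi$. For $m\ne1$ the module $\im\psi\nabla_A$ is irreducible by Lemma 8.1. With Theorem 7.1 this gives the stated formulas.

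For $m=1$, Lemma 8.1 gives $\Irr(\lambda)\simeq\im\nabla_C\nabla_B\nabla_A$. The kernel of $\nabla_C$ on $M[0,0,0,1]$ is $L^*\sh{11}$. It lies in the largest proper graded submodule, which is $\im\nabla_B$. The quotient $\im\nabla_B/\im\nabla_B\nabla_A$ is $\hat L^*\sh1$, and it has no factor $L^*\sh{11}$. So the kernel lies in $\im\nabla_B\nabla_A$, and we must also subtract $t^9{\cal R}$. \qed

The {\it size} of a module is its rank over $\C[\partial_1,\dots,\partial_5]$. It is the value of $(1-t^2)^5h(N)$ at $t=1$. Put
$$\sigma(p,v)=\frac p{18}\big(v^6-(3p^2+23)v^4+(3p^4+18p^2+139)v^2-p^6+5p^4-31p^2-117\big).$$

\begin{prop} The size of $\Irr(\lambda)$ is obtained from Theorem 8.1 by replacing $t$ by $1$, the constant series by $0$, $\cal R$ by $8$, $\cal D$ by $1024$, and
$$\begin{array}{lcl}
\Theta[m,n,0,0]&\mbox{by}&\sigma(m+1,\,m+2n+4),\\
\Theta[m,0,0,n],\ n\ge1,&\mbox{by}&-\sigma(m+n+4,\,n-m+1),\\
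\Theta[0,0,n,m],\ n\ge1,&\mbox{by}&\sigma(m+1,\,m+2n+6).
\end{array}$$
\end{prop}

\pf Let $p=m+1$ and $u=2n+m+5$. By Weyl's formula, $1024$ times the Euler number of ${\cal F}(n)$ equals
$$\frac p9(u^2-p^2)(u^2-(p-2)^2)(u^2-(p+2)^2)=\sigma(p,u-1)+\sigma(p,u+1).$$
So the alternating sum over ${\cal F}(n-k)$, $k\ge0$, telescopes to $\sigma(p,u+1)$. The error is $1-t$ times a rational function which is regular at $t=1$. It remains to substitute the values of $n$ from $(**)$. \qed

For example, $\Irr[m,0,0,0]$ has size $\frac83(m-1)(m+1)^2(m+3)$ for $m\ge2$. The modules with the weights $[0,1,0,0]$, $[0,0,0,1]$, $[1,1,0,0]$ and $[0,0,1,0]$ have sizes $512$, $1400$, $3704$ and $9208$.

\vskip 1cm
\centerline{\Large\bf References}
\vskip 0.5cm
\begingroup\parindent=0pt\parskip=5pt

[A] S. Arkhipov, Algebraic construction of contragradient quasi-Verma modules in positive characteristic, {\em Adv. Stud. Pure Math.} {\bf 40} (2004).

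[B] R. Bott, Homogeneous vector bundles, {\em Ann. of Math.} {\bf 66} (1957).

[BKL1] C. Boyallian, V. G. Kac and J. I. Liberati, Irreducible modules over finite simple Lie conformal superalgebras of type K, {\em J. Math. Phys.} {\bf 51} (2010).

[BKL2] C. Boyallian, V. G. Kac and J. I. Liberati, Classification of finite irreducible modules over the Lie conformal superalgebra $CK_6$, {\em Comm. Math. Phys.} {\bf 317} (2013).

[BKLR] C. Boyallian, V. G. Kac, J. I. Liberati and A. Rudakov, Representations of simple finite Lie conformal superalgebras of type W and S, {\em J. Math. Phys.} {\bf 47} (2006).

[BL] J. Bernstein and D. Leites, Invariant differential operators and irreducible representations of Lie superalgebras of vector fields, {\em Selecta Math. Soviet.} {\bf 1} (1981).

[C] M. Cederwall, $SL(5)$ supersymmetry, {\em Fortschr. Phys.} {\bf 69} (2021).

[CCK1] N. Cantarini, F. Caselli and V. G. Kac, Classification of degenerate Verma modules for $E(5,10)$, {\em Comm. Math. Phys.} (2021).

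[CCK2] N. Cantarini, F. Caselli and V. G. Kac, A Lie conformal superalgebra and duality of representations for $E(4,4)$, {\em Adv. Math.} (2024).

[EFS] D. Eisenbud, G. Fl{\o}ystad and F.-O. Schreyer, Sheaf cohomology and free resolutions over exterior algebras, {\em Trans. Amer. Math. Soc.} {\bf 355} (2003).

[GLS] P. Grozman, D. Leites and I. Shchepochkina, Invariant operators on supermanifolds and standard models, in {\em Multiple Facets of Quantization and Supersymmetry}, World Scientific, 2002.

[K1] V. G. Kac, Classification of infinite-dimensional simple linearly compact Lie superalgebras, {\em Adv. Math.} {\bf 139} (1998).

[K2] V. G. Kac, Classification of supersymmetries, {\em Proc. ICM Beijing}, Vol. I, 2002.

[KR1] V. G. Kac and A. Rudakov, Representations of the exceptional Lie superalgebra $E(3,6)$ II: Four series of degenerate modules, {\em Comm. Math. Phys.} {\bf 222} (2001).

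[KR2] V. G. Kac and A. Rudakov, Complexes of modules over exceptional Lie superalgebras $E(3,8)$ and $E(5,10)$, {\em Int. Math. Res. Not.} (2002).

[M] O. Mathieu, Classification of irreducible weight modules, {\em Ann. Inst. Fourier} {\bf 50} (2000).

[MMZ] C. Mart\'{\i}nez, O. Mathieu and E. Zelmanov, Cuspidal modules over superconformal algebras of rank $\geq1$, arXiv:2505.20974.

[MZ] C. Mart\'{\i}nez and E. Zelmanov, Irreducible representations of the exceptional Cheng--Kac superalgebra, {\em Trans. Amer. Math. Soc.} {\bf 366} (2014).

[PS] I. Penkov and V. Serganova, Generic irreducible representations of finite-dimensional Lie superalgebras, {\em Internat. J. Math.} {\bf 5} (1994).

[R] A. N. Rudakov, Irreducible representations of infinite-dimensional Lie algebras of Cartan type, {\em Math. USSR Izv.} {\bf 8} (1974).

[S] V. Serganova, On representations of Cartan type Lie superalgebras, {\em Amer. Math. Soc. Transl. Ser. 2} {\bf 213} (2005).

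\endgroup
\end{document}
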